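\documentclass[11pt,reqno,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mN}{\mathcal N}
\newcommand{\mK}{\mathcal K}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mR}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}

\title{Global exact controllability in arbitrary time\\ for KdV and its fully nonlinear perturbations}
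\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\textbf{Abstract.}
Let $g$ be any smooth function of polynomial growth. We show that the equation $u_t+u_{xxx}+g(u)_x=f$ on the circle is exactly controllable between data of any size, in any time, by a control supported in any open set. For KdV this holds in $H^s$ for all $s\ge0$, which answers a question of Laurent, Rosier and Zhang. On each ball of $H^s$, $s>9/2$, the property survives all small perturbations containing up to three space derivatives, with no structural assumption. In particular, the Hamiltonian hypothesis of Baldi, Floridia and Haus is not needed for small data controllability. Two Hamiltonian examples show that for large data the perturbation cannot be arbitrary. The proof uses high frequency waves to modify the flux $g$.
\emph{MSC2020:} 35Q53, 93B05, 93C20.
\end{small}

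\bigskip

\emph{Contents.}
\ref{sec:intro} Introduction ---
\ref{sec:red} Reduction to a parabolic equation ---
\ref{sec:loc} Controllability near a trajectory ---
\ref{sec:rel} Relaxation of the flux ---
\ref{sec:null} Null controllability for large data ---
\ref{sec:proofs} Proofs ---
\ref{sec:WP} Appendix A. Well-posedness of linear operators ---
\ref{sec:tame} Appendix B. Tame estimates.

\section{Introduction}\label{sec:intro}

Can a nonlinear dispersive wave of large amplitude be controlled in a short time from a small region? We study this question for the equations
\begin{equation}\label{eq}
u_t+u_{xxx}+\pa_x g(u)+\mN(x,u,u_x,u_{xx},u_{xxx})=f,\qquad x\in\T:=\R/2\pi\mathbb Z,
\end{equation}
where all functions are real-valued and the control $f$ acts on a nonempty open set $\om\subset\T$. KdV is the case $g(u)=u^2/2$, $\mN=0$. The perturbation $\mN$ may be nonlinear in the highest derivative.

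Baldi, Floridia and Haus \cite{BFH} proved exact controllability of \eqref{eq} in arbitrary time, with $g=0$ and the KdV term counted as part of $\mN$. Their data are small in a Sobolev space of large, unspecified index. Their nonlinearity is at least quadratic at the origin and has the form
\begin{equation}\label{ham}
\mN=\pa_x\{(\pa_u\mathcal F)(x,u,u_x)\}-\pa_{xx}\{(\pa_{u_x}\mathcal F)(x,u,u_x)\}+\mN_0(x,u,u_x).
\end{equation}
Baldi and Haus \cite{BH} removed a small loss of regularity from that theorem, under the same assumptions. Small data results for other quasi-linear Hamiltonian equations are in Alazard, Baldi and Han-Kwan \cite{ABH} and in Iandoli and Niu \cite{IN}. The structure matters for the Cauchy problem. Quasi-linear Hamiltonian KdV equations are locally well-posed for $s>9/2$ (Iandoli \cite{Ian}), whereas a general equation \eqref{eq} may behave like a forward or a backward heat equation (Roy \cite{Roy}).

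For KdV itself, Russell and Zhang \cite{RZ} controlled small data in arbitrary time. Laurent, Rosier and Zhang \cite{LRZ} controlled large data, in a time that depends on their size, and asked whether this dependence can be removed \cite[Remark 1.5(i)]{LRZ}. The results that we know for large data in small time use a force acting on the whole domain. Chapouly \cite{Cha} adds an $x$-independent force to the boundary controls, and Chen \cite{Chen} obtains approximate controllability with finitely many Fourier modes.

\subsection{Main result}

\emph{Notations.} For $u=\sum u_ke^{ikx}$, the norm of $H^s=H^s(\T,\R)$ is given by $\|u\|_s^2=\sum\la k\ra^{2s}|u_k|^2$, and $[u]$ is the mean of $u$. We write $j^3u:=(u,u_x,u_{xx},u_{xxx})$ and $\mN=\mN(x,z)$, $z=(z_0,\dots,z_3)$. We abbreviate $L^2(0,T;H^s)$ to $L^2H^s$, and likewise for other spaces, and we set
\[
X^s:=C([0,T],H^s)\cap L^2H^{s+1},\qquad Y^s:=L^2H^{s-1}.
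\]
A function is \emph{supported in $\om$} if it vanishes for $x$ outside a compact subset of $\om$.

\begin{theorem}[Global exact controllability]\label{thm:1}
Let $g\in C^\infty(\R)$ satisfy $|g(y)|\le C(1+|y|)^p$ for some $C,p$. Let $T,R>0$, let $\om\subset\T$ be a nonempty open set, let $s>9/2$ and $r:=\lceil s\rceil$. There are $\e,M>0$ with the following property. If $\mN$ is of class $C^r$ and
\begin{equation}\label{small}
\|\mN\|_{C^r(\T\times\{|z|\le M\})}\le\e,
\end{equation}
then for all $u_{in},u_{end}\in H^s$ of norm at most $R$ there exist $u\in X^s$ and $f\in X^{s-2}$, with $f$ supported in $\om$, that solve \eqref{eq} and satisfy
\begin{equation}\label{concl}
u(0)=u_{in},\qquad u(T)=u_{end},\qquad \|u\|_{X^s}+\|f\|_{X^{s-2}}\le M.
\end{equation}
In particular, for $\mN=0$ there is no restriction on the size of the data.

The solution is unique in the following sense. There is a second order differential operator $B_+$, whose coefficients are smooth, supported in $\om$ and depend only on $\om$, such that $u$ is the only solution in $X^s$ of
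\begin{equation}\label{closed}
v_t+v_{xxx}+\pa_xg(v)+\mN(x,j^3v)=f-B_+(v-u),\qquad v(0)=u_{in}.
\end{equation}
If $\mN$ has the form \eqref{ham}, this is also true with $B_+$ replaced by $0$.
\end{theorem}

The case $g=0$ gives, by scaling, small data controllability without \eqref{ham}.

\begin{corollary}[Small data, no structure]\label{cor}
Let $g=0$ and let $T,\om,s,r$ be as above. Let $\mN\in C^{r+1}$ satisfy $|\mN(x,z)|\le C|z|^2$ for $|z|\le1$. There is $\delta_*>0$ such that, whenever $\delta:=\|u_{in}\|_s+\|u_{end}\|_s\le\delta_*$, the conclusions of Theorem \ref{thm:1} hold with the bound $\|u\|_{X^s}+\|f\|_{X^{s-2}}\le M\delta$.
\end{corollary}

One might hope to drop \eqref{small}, at least for Hamiltonian perturbations. This is impossible.

\begin{proposition}[Obstructions]\label{prop:obs}
Assume that $\om$ is not dense in $\T$.

$(i)$ For every $g$ as in Theorem \ref{thm:1} there are $\psi\in C^\infty(\T)$ and an even integer $d\ge4$ with the following property. If $\mN=\e\,\pa_x(\psi'u^d)$, with any $\e>0$, then large positive constants cannot be driven to zero in any time.

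$(ii)$ For the equation $u_t+\pa_{xx}\big(u_x/\sqrt{1+u_x^2}\,\big)=f$ and any given $T$, large constants cannot be driven to zero in time $T$.
\end{proposition}

Both perturbations have the form \eqref{ham} with $\mN_0=0$. So, among the Hamiltonian densities $\mathcal F$, global controllability in arbitrary time holds for every $\mathcal F(u)$ whose derivative has polynomial growth, and it fails for some $\mathcal F(x,u)$ and for some $\mathcal F(u_x)$.

\begin{remark}
In Theorem \ref{thm:1} the state is as regular as the data, while the control has two derivatives less. This cannot be improved. Take $g=0$, $u_{in}=0$ and $\mN=-\e'u_{xx}$ with $\e'>0$ small. If $f\in CH^\mu$ with $\mu>s-2$, then Duhamel's formula gives $u(T)\in H^{s'}$ for some $s'>s$. Under \eqref{ham}, for small and very regular data, \cite{BH} gives $f\in CH^s$; Corollary \ref{cor} does not recover this.
\end{remark}

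\begin{remark}
The growth assumption on $g$ is used for controllability only in Lemma \ref{lem:tri}. We do not know whether it can be dropped. The proof gives no explicit values for $\e$ and $M$.
\end{remark}

\subsection{Description of the proof}

The wave $\lambda\cos(kx+k^3t)$ solves the Airy equation, and the control can switch it on and off quickly. If we add it to a slowly varying function $v$ and let $k\to\infty$, then $v$ obeys the same equation with $g(v)$ replaced by the average of $g(v+\lambda\cos\theta)$ over $\theta$. For $g(u)=u^3$ this adds a drift of speed $3\lambda^2/2$, which carries the solution into $\om$ as fast as we wish. The fluxes that can be imitated in this way form a closed convex set. We prove that it contains arbitrarily fast drifts, or arbitrary $x$-dependent forces (produced by three interacting waves), or a polynomial of degree at most two. The quadratic case is reduced to the cubic one by the Miura transform \cite{Miu}.

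The drift created by high frequencies in periodic modified KdV is a known phenomenon. Molinet \cite{Mol} proved that the flow of that equation is not weakly continuous in $L^2$, and transferred this to KdV by the Miura transform. Here the drift is used as a control. Passing through a large auxiliary trajectory is the idea of Coron's return method \cite{Cor}. Enlarging a control system by convexity and limits comes from geometric control, as in Agrachev and Sarychev \cite{AS}.

All the estimates rest on a feedback, supported in $\om$, which conjugates $\pa_x^3$ to the parabolic operator $(\pa_x-1)^3$. This is a periodic form of Kato's exponential weights \cite{Kat}. It absorbs the second order terms that \eqref{ham} was needed for. To include $\mN$ we paralinearize it, glue a forward solution to a backward one, and remove the gluing error, which is more regular, by a linear control. The use of smoothing in this way is close to Littman and Taylor \cite{LT}.

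\subsection{Byproduct: KdV in every $H^s$, $s\ge0$}

For KdV we can lower the regularity and avoid the loss in the control. Solutions are understood in the sense of Bourgain \cite{Bou}, as in \cite{RZ,LRZ}.

\begin{theorem}\label{thm:kdv}
Let $s\ge0$, $T>0$, and let $\om\subset\T$ be a nonempty open set. For all $u_{in},u_{end}\in H^s$ there is $f\in L^2H^s$, supported in $\om$, such that the solution of
\[
u_t+u_{xxx}+uu_x=f,\qquad u(0)=u_{in}
\]
satisfies $u(T)=u_{end}$. If $[u_{in}]=[u_{end}]$, one can take $[f(t)]=0$ for all $t$.
\end{theorem}

The controls in \cite{RZ,LRZ} have the form $\chi\,(h-\int\chi h)$, where $\chi$ is smooth and $\{\chi>0\}=\om$. A control with zero mean supported in $\om$ has this form, with $h=f/\chi$. Hence Theorem \ref{thm:kdv} answers the question in \cite{LRZ}.

\subsection{Organization of the paper}

Section \ref{sec:red} introduces the feedback and solves a linear control problem. Section \ref{sec:loc} treats the perturbation $\mN$ near a given trajectory. Sections \ref{sec:rel} and \ref{sec:null} construct trajectories for large data when $\mN=0$. The results stated above are proved in Section \ref{sec:proofs}. The two appendices contain the linear energy estimate and the paralinearization.

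\section{Reduction to a parabolic equation}\label{sec:red}

\subsection{The feedback}

After a translation, $[-2a,2a]\subset\om$ for some $a\in(0,1)$. Let $I:=(a,2\pi-a)$. Fix $\beta\in C^\infty(\T)$, supported in $(-a,a)$, with $\beta\ge0$ and $[\beta]=1$. The function $q(x):=\exp\int_0^x(1-\beta)$ is periodic, and
\[
A_+:=(\pa_x-\beta)^3=q^{-1}(\pa_x-1)^3q,\qquad A_-:=(\pa_x+\beta)^3=q\,(\pa_x+1)^3q^{-1}.
\]
The operators $B_\pm:=A_\pm-\pa_x^3$ have order two and coefficients supported in $(-a,a)$, so they can be included in the control. Since $\mathrm{Re}\,(ik-1)^3=3k^2-1$, for bounded $t>0$ we have
\begin{equation}\label{heat}
\|e^{-tA_+}h\|_\nu\le Ct^{-(\nu-\mu)/2}\|h\|_\mu,\qquad \mu\le\nu.
\end{equation}
We denote by $\Pi_b$ the paraproduct by $b$ (Section \ref{sec:tame}). The next lemma is proved in Section \ref{sec:WP}.

\begin{lemma}\label{lem:lin}
Let $\mu>1/2$. There is $b_*>0$ such that, if $\|b\|_{L^\infty W^{1,\infty}}\le b_*$, $c\in L^\infty H^\mu$, $F\in Y^\mu$ and $h_0\in H^\mu$, then the problem
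\[
h_t+A_+h+\Pi_b\pa_x^3h+\pa_x(ch)=F,\qquad h(0)=h_0
\]
has a unique solution in $L^\infty H^\mu\cap L^2H^{\mu+1}$. It belongs to $X^\mu$, and
\[
\|h\|_{X^\mu}\le C(\|h_0\|_\mu+\|F\|_{Y^\mu}),
\]
where $C$ depends only on $\mu,T,\beta$ and a bound for $c$. The same holds with $A_-$ in place of $A_+$ and the datum given at $t=T$.
\end{lemma}

\subsection{A linear control problem}

Fix an interval $J=[t_1,t_2]\subset(0,T)$ and a smooth function $\eta(t)$ equal to $1$ for $t\le t_1$ and to $0$ for $t\ge t_2$. For $\kappa\in\R$ let $L_\kappa:=\pa_t+\pa_x^3+\kappa\pa_x$. Part $(i)$ below is classical \cite{RZ,LRZ}; we prove it in the form that we need.

\begin{lemma}\label{lem:W}
Let $\mu\ge0$, and let $e\in L^2H^\mu$ vanish for $t\notin J$.

$(i)$ For $h_0\in H^\mu$ there is $\ph\in CH^\mu$, supported in $J\times(-a,a)$, such that the solution of $L_\kappa h=e+\ph$, $h(0)=h_0$ vanishes for $t\ge t_2$. The map $(h_0,e)\mapsto\ph$ is linear and bounded.

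$(ii)$ There is a bounded linear map $e\mapsto(w,\ph)\in X^{\mu+1}\times X^{\mu-1}$ such that $L_\kappa w=e+\ph$, the function $w$ vanishes for $t\notin J$, and $\ph$ is supported in $J\times(-a,a)$.
\end{lemma}

\begin{proof}
$(i)$ Let $U(t)e^{ikx}:=e^{i\lambda_kt}e^{ikx}$, with $\lambda_k:=k^3-\kappa k$. Take a smooth $\vartheta\ge0$, supported in $J$, with $\int\vartheta=1$, and set $\Gamma:=\int\vartheta(t)U(-t)\beta U(t)\,dt$. The matrix of $\Gamma$ has entries $\beta_{k-l}\int\vartheta\,e^{i(\lambda_l-\lambda_k)t}dt$. The diagonal entries equal $1$. For $k\ne l$ we have $|\lambda_k-\lambda_l|\ge\frac12(k^2+l^2)-|\kappa|$. Hence $\Gamma$ is the identity plus a smoothing operator.

If $\Gamma\psi=0$, then $\psi$ is smooth and $\iint\vartheta\beta|U(t)\psi|^2=0$, so $U(t)\psi$ vanishes on an open rectangle. The characteristic lines of $L_\kappa$ are $t=\mathrm{const}$. By Holmgren's theorem \cite[Theorem 8.6.8]{Hor}, $U(t)\psi$ vanishes on a horizontal strip, so $\psi=0$. Therefore $\Gamma$ is invertible on $H^\mu$, and we take
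\[
\ph(t):=-\vartheta(t)\beta\,U(t)\,\Gamma^{-1}\Big(h_0+\int U(-t')e(t')\,dt'\Big).
\]

$(ii)$ By Lemma \ref{lem:lin}, the problems $(L_\kappa+B_\pm)w^\pm=e$, with $w^+(0)=0$ and $w^-(T)=0$, have solutions in $X^{\mu+1}$. The function $w_1:=\eta w^++(1-\eta)w^-$ vanishes for $t\notin J$, and
\[
L_\kappa w_1=e+\ph_1+e_1,\qquad \ph_1:=-\eta B_+w^+-(1-\eta)B_-w^-,\qquad e_1:=\eta'(w^+-w^-).
\]
Since $e_1\in L^2H^{\mu+2}$, part $(i)$ gives $w_2,\ph_2\in CH^{\mu+2}$, vanishing for $t\notin J$, with $L_\kappa w_2=-e_1+\ph_2$. Take $w:=w_1+w_2$ and $\ph:=\ph_1+\ph_2$.
\end{proof}

\section{Controllability near a trajectory}\label{sec:loc}

In this section $g$ is any smooth function. The unperturbed equation is
\begin{equation}\label{gkdv}
u_t+u_{xxx}+\pa_xg(u)=f.
\end{equation}

\begin{proposition}\label{prop:loc}
Let $s>9/2$ and $R>0$. Let $(\bar u,\bar f)\in X^s\times X^{s-2}$ solve \eqref{gkdv}, with $\bar f$ supported in $\om$ and $\bar u=0$ for $t\in J$. There are $\delta,\e,M>0$ such that, if \eqref{small} holds, $\|u_{in}\|_s,\|u_{end}\|_s\le R$ and
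\[
\|u_{in}-\bar u(0)\|_{s-1}+\|u_{end}-\bar u(T)\|_{s-1}\le\delta,
\]
then \eqref{eq}, \eqref{concl} have a solution with $f$ supported in $\om$. If $\bar u\equiv0$, then $f(0)=-B_+u_{in}$ and $f(T)=-B_-u_{end}$.
\end{proposition}

\begin{proof}
Set $c:=g'(\bar u)\in CH^s$ and $\bar L:=\pa_t+\pa_x^3+\pa_x(c\,\cdot)$. On $J$ we have $\bar L=L_\kappa$ with $\kappa=g'(0)$. Moreover $\bar L\bar u=\bar f+\pa_x(c\bar u-g(\bar u))\in Y^s$. Define
\[
\mathcal Q(u):=g(u)-g(\bar u)-c(u-\bar u),\quad b:=(\pa_{z_3}\mN)(x,j^3u),\quad \mR(u):=\mN(x,j^3u)-\Pi_b\pa_x^3u.
\]
Then \eqref{eq} is equivalent to
\begin{equation}\label{para}
(\bar L+\Pi_b\pa_x^3)u=\bar L\bar u-\pa_x\mathcal Q(u)-\mR(u)+f-\bar f.
\end{equation}

\emph{The fixed point map.} For $M_1\ge\|\bar u\|_{X^s}$ and $0<\rho\le1$, let $\mathcal B$ be the set of pairs $(u,w)$ with
\[
\|u\|_{X^s}\le M_1,\qquad \|u-\bar u\|_{X^{s-1}}+\|w\|_{X^{s+1}}\le\rho.
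\]
Here we replace continuity in time by essential boundedness. Then $\mathcal B$ is a nonempty closed convex subset of $L^2((0,T)\times\T)^2$. Take $M$ as in Lemma \ref{lem:para}. Constants denoted by $C$ are independent of $M_1,\rho,\delta,\e$, while $C_1$ may depend on $M_1$.

Given $(u,w)\in\mathcal B$, let $F:=-\pa_x\mathcal Q(u)-\mR(u)-\Pi_b\pa_x^3w$. With $h=u-\bar u$, Taylor's formula and the tame estimates give
\[
\|\mathcal Q(u)\|_s\le C\|h\|_{L^\infty}\|h\|_s+C\|h\|_{L^\infty}^2(1+\|\bar u\|_s).
\]
Together with Lemma \ref{lem:para}, this yields
\[
\|b\|_{L^\infty W^{1,\infty}}\le C_1\e,\qquad \|F\|_{Y^s}\le C\rho^2+C_1\e.
\]
For $\e$ small, Lemma \ref{lem:lin} provides $u^\pm\in X^s$ with
\[
(\bar L+\Pi_b\pa_x^3+B_\pm)u^\pm=\bar L\bar u+B_\pm\bar u+F,\qquad u^+(0)=u_{in},\quad u^-(T)=u_{end}.
\]
The differences $h^\pm:=u^\pm-\bar u$ solve the same equations with right-hand side $F-\Pi_b\pa_x^3\bar u$. Let $\sigma:=\delta+\rho^2+C_1\e$. Lemma \ref{lem:lin}, with $\mu=s$ and $\mu=s-1$, gives
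\[
\|u^\pm\|_{X^s}\le C(R+1+\sigma),\qquad \|h^\pm\|_{X^{s-1}}\le C\sigma.
\]
Let $(\tilde w,\ph)$ be given by Lemma \ref{lem:W}$(ii)$ with $\mu=s$ and $e=-\eta'(h^+-h^-)$. Then $\|\tilde w\|_{X^{s+1}}\le C\sigma$. We set
\[
\tilde u:=\eta u^++(1-\eta)u^-+\tilde w,\qquad \Phi(u,w):=(\tilde u,\tilde w).
\]
Thus $\|\tilde u\|_{X^s}\le C(R+1+\sigma)$ and $\|\tilde u-\bar u\|_{X^{s-1}}+\|\tilde w\|_{X^{s+1}}\le C\sigma$. We choose first $M_1\ge C(R+2)$, then $\rho$ with $C\rho\le1/2$, and finally $\delta,\e$ so small that $\sigma\le1$ and $C\sigma\le\rho$. Then $\Phi$ maps $\mathcal B$ into itself.

\emph{Compactness and continuity.} By the equations, $\pa_t\tilde u$ and $\pa_t\tilde w$ are bounded in $L^2H^{s-2}$. Hence $\Phi(\mathcal B)$ is relatively compact. Let $(u_n,w_n)\to(u,w)$ in $\mathcal B$. By interpolation $u_n\to u$ in $L^2H^s$, so $b_n\to b$ in $L^2L^\infty$ and $F_n\to F$ as distributions. Every weak limit of $u_n^\pm$ therefore solves the problem that defines $u^\pm$. By uniqueness, $\Phi(u_n,w_n)\to\Phi(u,w)$ weakly, and by compactness also strongly. Schauder's theorem gives a fixed point $(u,w)$.

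\emph{Conclusion.} At the fixed point, $u=\tilde u\in X^s$ has the required values at $t=0,T$, and
\[
(\bar L+\Pi_b\pa_x^3)u=\bar L\bar u+F+\Pi_b\pa_x^3w+\ph-\eta B_+h^+-(1-\eta)B_-h^-.
\]
This is \eqref{para} with $f:=\bar f+\ph-\eta B_+h^+-(1-\eta)B_-h^-$. This function is supported in $\om$, is bounded in $X^{s-2}$, and has the stated end values when $\bar u\equiv0$. We enlarge $M$ to obtain \eqref{concl}.
\end{proof}

\section{Relaxation of the flux}\label{sec:rel}

In this section $\mN=0$, and we work in $H:=H^{3/4}\subset C(\T)$.

\subsection{Step 1. Weak stability}

On a time interval $[0,\tau]$, let $Z$ be the space of $v\in CH$ with $(\pa_t+A_+)v\in L^\infty H^{-1}$. Its elements are given by Duhamel's formula. Let $\mD F(t):=\int_0^te^{-(t-t')A_+}F(t')\,dt'$. By \eqref{heat}, $\mD$ is bounded from $L^\infty H^{-1}$ to $L^\infty H^{7/8}\cap W^{1,\infty}H^{-3}$. By Ascoli's theorem,
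\begin{equation}\label{compact}
F_n\to0\ \text{ weakly-$*$ in }L^\infty H^{-1}\quad\Longrightarrow\quad \mD F_n\to0\ \text{ in }CH.
\end{equation}

A \emph{flux} is a measurable function $G(t,x,y)$ on $[0,\tau]\times\T\times\R$ which, for $y$ in any bounded set, is bounded and Lipschitz in $y$, uniformly in $(t,x)$. We write $G_n\wto G$ if these bounds are uniform in $n$ and $G_n(\cdot,\cdot,y)\to G(\cdot,\cdot,y)$ weakly-$*$ in $L^\infty$ for every $y$. A flux given only for $x\in I$ is extended by zero. A \emph{$G$-trajectory} is a function $v\in Z$ such that
\[
v_t+v_{xxx}+\pa_x\{G(t,x,v)\}=0\quad\text{in }(0,\tau)\times I.
\]
This notion depends only on the restriction of $G$ to $x\in I$.

\begin{lemma}\label{lem:stab}
Let $v\in Z$ and $G_n\wto G$. Let $e_n\to0$ weakly-$*$ in $L^\infty H^{-1}$, and let $\alpha_n\to0$ in $H$. For large $n$ the problem
\begin{equation}\label{stab}
h_t+A_+h+\pa_x\{G_n(t,x,v+h)-G(t,x,v)\}=e_n,\qquad h(0)=\alpha_n
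\end{equation}
has a solution $h_n\in Z$, and $h_n\to0$ in $CH$. If $v$ is a $G$-trajectory and $e_n=0$, then $v+h_n$ is a $G_n$-trajectory.
\end{lemma}

\begin{proof}
We omit the arguments $t,x$. The function $v$ is a uniform limit of step functions, so $G_n(v)\to G(v)$ weakly-$*$. By \eqref{compact},
\[
\rho_n:=e^{-tA_+}\alpha_n+\mD\big(e_n-\pa_x\{G_n(v)-G(v)\}\big)\to0\quad\text{in }CH.
\]
Problem \eqref{stab} reads $h=\rho_n-\mD\pa_x\{G_n(v+h)-G_n(v)\}$. Use the norm $\sup_te^{-\gamma t}\|h(t)\|_H$. By \eqref{heat}, on the set $\|h\|_{CH}\le1$ the right-hand side has Lipschitz constant at most $C\int_0^\infty e^{-\gamma t}t^{-7/8}dt$. This is at most $1/2$ for a large $\gamma$ independent of $n$. For large $n$, the contraction principle gives a solution whose norm is at most twice that of $\rho_n$. The last assertion holds because $A_+=\pa_x^3$ on $I$.
\end{proof}

\subsection{Step 2. The fluxes that can be imitated}

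For $u_0,u_1\in H$, write $u_0\to_\tau u_1$ if $u_1$ is in the $H$-closure of the set of final values of $g$-trajectories on $[0,\tau]$ that start at $u_0$. This relation is closed in $u_1$. It is also transitive: $u_0\to_\tau u_1$ and $u_1\to_{\tau'}u_2$ imply $u_0\to_{\tau+\tau'}u_2$. Indeed, take a trajectory from $u_1$ that ends near $u_2$. By Lemma \ref{lem:stab}, every datum close enough to $u_1$ has a trajectory that ends near $u_2$, and we concatenate.

Let $\mK$ be the set of time-independent fluxes $G(x,y)$, $x\in I$, such that
\[
v(0)\to_\tau v(\tau)\quad\text{for every $\tau>0$ and every $G$-trajectory $v$ on $[0,\tau]$}.
\]
Let $\mC:=\{Q:\ g+\Lambda Q\in\mK\ \text{for all }\Lambda\ge0\}$.

\begin{lemma}\label{lem:K}
The set $\mK$ contains $g$, is invariant under addition of constants, is convex, and is closed under $\wto$. Consequently $\mC$ is a convex cone, closed under $\wto$, that contains the constants.
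\end{lemma}

\begin{proof}
The first two properties are clear. Let $G_n\in\mK$, $G_n\wto G$, and let $v$ be a $G$-trajectory. Lemma \ref{lem:stab} gives $G_n$-trajectories $v_n$ with $v_n(0)=v(0)$ and $v_n(\tau)\to v(\tau)$. Since $v(0)\to_\tau v_n(\tau)$, we get $v(0)\to_\tau v(\tau)$.

For convexity, let $G',G''\in\mK$ and $0<\lambda<1$. Divide $[0,\tau]$ into $n$ equal intervals. Let $G_n=G'$ on the first fraction $\lambda$ of each of them, and $G_n=G''$ on the rest. Then $G_n\wto\lambda G'+(1-\lambda)G''$. By transitivity, every $G_n$-trajectory satisfies $v_n(0)\to_\tau v_n(\tau)$, and we conclude as before.
\end{proof}

\subsection{Step 3. Averaging by high frequency waves}

The symbol $\E$ denotes the average over $(\theta,\phi)\in\T^2$.

\begin{lemma}\label{lem:av}
Let $G=G(y)$ belong to $\mK$, and let $\alpha,\alpha',\psi_0\in\R$, $\xi>0$. Then $\mK$ contains
\[
\bar G(x,y):=\E\,G\big(y+\alpha\cos\theta+\alpha'\cos\phi\,\cos(\theta+\psi_0-\xi x)\big),\qquad x\in I.
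\]
\end{lemma}

\begin{proof}
For large $k$ let $\ell:=k-\xi$. Define $\Delta>0$ by $\ell^3+3\ell\Delta^2=k^3$, and let $\Omega:=3\ell^2\Delta+\Delta^3$. Then $(\ell\pm\Delta)^3=k^3\pm\Omega$. Hence
\[
W_k:=\alpha\cos(kx+k^3t)+\alpha'\cos(\Delta x+\Omega t)\cos(\ell x+k^3t+\psi_0)
\]
solves $(\pa_t+\pa_x^3)W_k=0$ on $\R^2$. We have $\Delta\sim(\xi k)^{1/2}$, so $1\ll\Omega\ll k^3$. Put $\theta_k:=kx+k^3t$ and $\phi_k:=\Delta x+\Omega t$. For integers $(n_1,n_2)\ne(0,0)$, the function $e^{i(n_1\theta_k+n_2\phi_k)}$ tends weakly to zero. Approximating by trigonometric polynomials in $(\theta,\phi)$, we get $G(y+W_k)\wto\bar G$ for $x\in I$.

Take $\zeta\in C_c^\infty(0,2\pi)$ with $\zeta=1$ on $I$. Take $\vartheta_k\in C_c^\infty(0,\tau)$ with $0\le\vartheta_k\le1$, $|\vartheta_k'|\le k^{1/2}$ and $\vartheta_k\to1$ pointwise. Set
\[
w_k:=\vartheta_k\zeta W_k,\qquad e_k:=-\vartheta_k'\zeta W_k,\qquad G_k(t,x,y):=G(y+w_k)\quad(x\in I).
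\]
Then $G_k\wto\bar G$. The space frequencies of $W_k$ exceed $k/2$, so $\|e_k\|_{L^\infty H^{-1}}\le Ck^{-1/2}$.

Let $v$ be a $\bar G$-trajectory, and let $h_k$ solve \eqref{stab} with the fluxes $G_k,\bar G$, the source $e_k$ and zero datum. On $I$ we have $(\pa_t+\pa_x^3)w_k=-e_k$. Therefore $v+h_k+w_k$ is a $G$-trajectory from $v(0)$ to $v(\tau)+h_k(\tau)$. Since $G\in\mK$ and $h_k(\tau)\to0$, we obtain $v(0)\to_\tau v(\tau)$.
\end{proof}

\subsection{Step 4. A trichotomy}

\begin{lemma}\label{lem:tri}
If $g$ has polynomial growth, at least one of the following holds:

$(a)$ $\mK$ contains a polynomial in $y$ of degree at most two;

$(b)$ $\mC$ contains $y$ or $-y$;

$(c)$ $\mC$ contains every function $m(x)$ that is continuous on $\bar I$.

\noindent If $g$ is a polynomial of degree three, then $(b)$ holds.
\end{lemma}

\begin{proof}
For cubic $g$ we have $\E g(y+\alpha\cos\theta)=g(y)+\alpha^2g''(y)/4$, which gives $(b)$. In general we may assume that $p\ge2$ is an integer.

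\emph{Gaussian averages.} Apply Lemma \ref{lem:av} six times with $\alpha=1$, $\alpha'=0$. The law of $\cos\theta$ has Fourier transform $O(|\xi|^{-1/2})$. So we obtain $g_1\in\mK$ which is the convolution of $g$ with a compactly supported $C^1$ density. Thus $g_1$ and $g_1'$ are both $O(\la y\ra^p)$. Apply the lemma $n$ more times with $\alpha=2\sqrt{\sigma/n}$, $\alpha'=0$, and let $n\to\infty$. The corresponding sums of $n$ independent variables have moments bounded uniformly in $n$. The central limit theorem and Lemma \ref{lem:K} give
\[
G_\sigma:=e^{\sigma\pa_y^2}g_1\in\mK\qquad\text{for all }\sigma>0.
\]
For $\sigma\ge1$ and $|y|\le\sqrt\sigma$ we have $|G_\sigma^{(j)}(y)|\le C_j\sigma^{(p-j)/2}$. Set
\[
N:=3p,\qquad\lambda:=\sigma^{1/3},\qquad b_j(\sigma):=G_\sigma^{(j)}(0),\qquad P_\sigma(y):=\sum_{j\le N}b_j\frac{y^j}{j!}.
\]
For large $\sigma$, Taylor's formula gives
\begin{equation}\label{taylor}
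|G_\sigma-P_\sigma|+|G_\sigma'-P_\sigma'|\le C\lambda^{N+1}\sigma^{(p-N-1)/2}=C\sigma^{-1/6}\qquad\text{for }|y|\le3\lambda.
\end{equation}
Let $O$ be the set of odd $j\in[1,N]$, let $V$ be the set of even $j\in[4,N]$, and let
\[
n(\sigma):=\sum_{j\in O}|b_j|\lambda^{j-1}+\sum_{j\in V}|b_j|\lambda^j.
\]

\emph{First case: $n/(1+|b_2|)$ is bounded for $\sigma\ge1$.} The heat equation gives $b_2'=b_4$, so $|b_2'|\le C\sigma^{-4/3}(1+|b_2|)$. Hence $b_2$ is bounded, and so is $n$. It follows that $b_1$ is bounded and that $b_j\to0$ for $3\le j\le N$. By \eqref{taylor}, a subsequence of $G_\sigma-b_0$ converges to a polynomial of degree at most two. This is $(a)$.

\emph{Second case: $n/(1+|b_2|)\to\infty$ along a sequence $\sigma\to\infty$.} Along a subsequence,
\[
b_j\lambda^{j-1}/n\to c_j\quad(j\in O),\qquad b_j\lambda^j/n\to c_j\quad(j\in V),\qquad\sum|c_j|=1.
\]
Let $W_\psi:=\cos\theta+\cos\phi\cos(\theta+\psi)$ and $m_j(\psi):=\E W_\psi^j$. Then $m_j=0$ for odd $j$. For even $j$,
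\[
m_j(\psi)=\E(\cos^j\theta)\ \E\big(1+\cos^2\phi+2\cos\phi\cos\psi\big)^{j/2}.
\]
This is a positive polynomial in $\cos^2\psi$ with nonnegative coefficients. It is constant for $j=0,2$ and nonconstant for $j\ge4$. Since $\int_\T\cos^{2l}\psi\,\cos2\psi\,d\psi>0$ for $l\ge1$,
\begin{equation}\label{harm}
\int_\T m_j(\psi)\cos2\psi\,d\psi>0\qquad\text{for }j\in V.
\end{equation}

Fix $\rho\in[0,1]$, $\xi>0$, $\psi_0\in\R$, and put $\psi=\psi_0-\xi x$. By Lemma \ref{lem:av}, $\E G_\sigma(y+\rho\lambda W_\psi)\in\mK$. By \eqref{taylor} this flux equals
\[
\sum_{0\le i\le j\le N}b_j\,\frac{y^i\,(\rho\lambda)^{j-i}\,m_{j-i}(\psi)}{i!\,(j-i)!}+o(1),
\]
locally uniformly in $y$, together with its $y$-derivative. The terms with $i=0$ and $j\in\{0,2\}$ are constant. The terms with $i\ge2$ are $O(|b_2|+n\lambda^{-2})=o(n)$. Let $\Gamma_\sigma\in\mK$ be the flux with the constant terms removed. Then $\Gamma_\sigma/n\wto Q_\rho(\psi_0-\xi x,y)$, where
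\[
Q_\rho(\psi,y):=y\sum_{j\in O}c_j\frac{\rho^{j-1}m_{j-1}(\psi)}{(j-1)!}+\sum_{j\in V}c_j\frac{\rho^jm_j(\psi)}{j!}.
\]
For $\Lambda\ge0$ and large $n$, the flux $(1-\Lambda/n)g+(\Lambda/n)\Gamma_\sigma$ belongs to $\mK$. In the limit we find $Q_\rho(\psi_0-\xi x,y)\in\mC$. By Lemma \ref{lem:K} and Riemann sums, $\mC$ also contains the integrals of these functions in $\psi_0$ against continuous nonnegative weights.

Suppose that $c_j\ne0$ for some $j\in O$. The average in $\psi_0$ is a constant plus a multiple of $y$, and the coefficient of $y$ is a nonzero polynomial in $\rho$. Thus $(b)$ holds.

Otherwise $Q_\rho$ is an even function of $\psi$ alone. By \eqref{harm} we can choose $\rho$ so that $\gamma:=\int_\T Q_\rho\cos2\psi\,d\psi\ne0$. Integration against the weight $1+\cos(2\psi_0-\psi_1)$ gives a constant plus $\gamma\cos(2\xi x-\psi_1)$. Since $\xi>0$ and $\psi_1$ are arbitrary, $\mC$ contains all trigonometric polynomials in $x$. They are dense in $C(\bar I)$, so $(c)$ holds.
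\end{proof}

\section{Null controllability for large data}\label{sec:null}

\begin{proposition}\label{prop:null}
Let $g,T,\om,s$ be as in Theorem \ref{thm:1}, and let $u_0\in H^s$. There is a solution $(u,f)\in X^s\times X^{s-2}$ of \eqref{gkdv}, with $f$ supported in $\om$, such that $u(0)=u_0$, $u(T)=0$ and $f(T)=0$.
\end{proposition}

We first reduce this to an approximate statement.

\begin{lemma}\label{lem:app}
Let $u_0\in H^s$. Assume that for all $T,\epsilon>0$ there is a $g$-trajectory $u$, on some interval $[0,\tau]$ with $\tau\le T$, such that $u(0)=u_0$ and $\|u(\tau)\|_H<\epsilon$. Then the conclusion of Proposition \ref{prop:null} holds for $u_0$ and every $T$.
\end{lemma}

\begin{proof}
It is enough to reach zero in time at most $3T$. Such a trajectory solves
\begin{equation}\label{cl}
u_t+A_+u+\pa_xg(u)=\ph
\end{equation}
on $\T$, with $\ph\in L^\infty H^{-1}$ vanishing on $I$. Choose $\ph_n\in C_c^\infty((0,\tau)\times\om)$ converging weakly-$*$ to $\ph$. Apply Lemma \ref{lem:stab} with $G_n=G=g$ on the whole circle and $e_n=\ph_n-\ph$. It shows that we may assume $\ph\in C_c^\infty((0,\tau)\times\om)$.

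Let $\epsilon'\in(0,1)$. By Lemma \ref{lem:stab} with $v=0$, if $\epsilon$ is small enough, the solution of \eqref{cl} continues on $[\tau,\tau+T]$ with $\ph=0$, and $\|u(t)\|_H\le\epsilon'$ there.

Since $u$ is bounded, $\|\pa_xg(u)\|_{\mu-1}\le C\|u\|_\mu$ for $3/4\le\mu\le s$. By Lemma \ref{lem:lin} with $b=c=0$, $u\in L^2H^\mu$ implies $u\in X^\mu\subset L^2H^{\mu+1}$. After finitely many steps, $u\in X^s$ on $[0,\tau+T]$. Now repeat these steps on $[\tau,\tau+T]$, multiplying $u$ by nested time cutoffs that vanish near $\tau$. We get $\|u(\tau+T)\|_s\le C\epsilon'$, with $C$ independent of $\epsilon'$ and $\tau$.

So far the control in \eqref{gkdv} is $f=\ph-B_+u\in X^{s-2}$. For $\epsilon'$ small, Proposition \ref{prop:loc} with $\bar u\equiv0$ and $\mN=0$ drives $u(\tau+T)$ to zero in time $T$. Its control starts from $-B_+u(\tau+T)$ and ends at zero, so the total control is continuous in time.
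\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
We verify the hypothesis of Lemma \ref{lem:app} in each case of Lemma \ref{lem:tri}.

\emph{Cases $(b)$ and $(c)$.} In case $(b)$, let $Q=\iota y\in\mC$ with $\iota=\pm1$, and set
\[
V(t,x):=u_0(x-\iota t)\Big(1-\frac1{2\pi}\int_0^t\beta(x-\iota t')\,dt'\Big).
\]
In case $(c)$, let $\iota:=0$, $Q(x):=\frac1{2\pi}\int_a^xu_0$ and $V:=(1-\frac t{2\pi})u_0$. In both cases
\[
V(0)=u_0,\qquad V(2\pi)=0,\qquad V_t+\pa_x\{Q(x,V)\}=0\quad\text{on }I.
\]
For large $\Lambda$, let $\tau:=2\pi/\Lambda$ and $V^\Lambda(t):=V(\Lambda t)$. On $[0,\tau]$ we solve
\[
h_t+A_+h+\Lambda\iota(\pa_x-\beta)h+\pa_x\{g(V^\Lambda+h)+V^\Lambda_{xx}\}=0,\qquad h(0)=0.
\]
The linear part generates the semigroup $q^{-1}e^{-t(\pa_x-1)^3}e^{-t\Lambda\iota(\pa_x-1)}q$. For $t\le\tau$ it satisfies \eqref{heat} uniformly in $\Lambda$. Hence, on the unit ball of $C([0,\tau],H)$, the Duhamel map has size and Lipschitz constant $O(\tau^{1/8})$. So there is a solution with $\|h\|_{CH}\le C\tau^{1/8}$.

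The function $V^\Lambda+h$ is a $(g+\Lambda Q)$-trajectory from $u_0$ to $h(\tau)$. Since $g+\Lambda Q\in\mK$, we have $u_0\to_\tau h(\tau)$. Letting $\Lambda\to\infty$ verifies the hypothesis of Lemma \ref{lem:app}. In particular, the proposition is now proved for all cubic polynomials $g$.

\emph{Case $(a)$.} Let $P(y)=\alpha y^2+\kappa y\in\mK$. It suffices to find, for each $T$, a $P$-trajectory from $u_0$ to $0$ on $[0,T]$, because then $u_0\to_T0$. If $\alpha=0$, use Lemma \ref{lem:W}$(i)$.

Let $\alpha\ne0$, and choose $\nu>0$ so large that $U_0:=\nu^2-\alpha u_0/3>0$. The interval $[\min\sqrt{U_0},\max\sqrt{U_0}]$ is forward invariant for the equation $v'+v^2=U_0$. Its period map therefore has a fixed point, and we get a periodic solution $v_0\in H^{s+1}$. Consider
\[
v_t+v_{xxx}+(\kappa+6\nu^2-6v^2)v_x=f_1.
\]
The function $v-\nu$ solves \eqref{gkdv} with a cubic flux. By the case already proved, with index $s+1$ and control region $(-a,a)$, there is a solution $v\in X^{s+1}$ with $v(0)=v_0$, $v(T)=\nu$, and with $f_1\in X^{s-1}$ supported in $(-a,a)$. Set $u:=\frac3\alpha(\nu^2-v_x-v^2)$. Then $u(0)=u_0$ and $u(T)=0$, and Miura's identity gives
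\[
u_t+u_{xxx}+(2\alpha u+\kappa)u_x=-\frac3\alpha(\pa_x+2v)f_1.
\]
The right-hand side vanishes on $I$, so $u$ is the required $P$-trajectory.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:1} and Corollary \ref{cor}}

\emph{Existence.} Equation \eqref{gkdv} is invariant under $u(t,x)\mapsto u(T-t,-x)$, $f(t,x)\mapsto-f(T-t,-x)$. Apply Proposition \ref{prop:null} twice, once to the reflected datum and control region. For each pair $(u_{in},u_{end})$ we obtain a solution $(\bar u,\bar f)\in X^s\times X^{s-2}$ of \eqref{gkdv} that joins the two data and vanishes on $J=[T/3,2T/3]$. Proposition \ref{prop:loc} associates with it constants $\e,M$ and a neighborhood of the pair in $(H^{s-1})^2$. The set of pairs with $\|u_{in}\|_s,\|u_{end}\|_s\le R$ is compact in $(H^{s-1})^2$. We cover it by finitely many of these neighborhoods and take the smallest $\e$ and the largest $M$.

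\emph{Uniqueness.} Let $v\in X^s$ be another solution and $h:=v-u$. It suffices to show that $h(t_0)=0$ implies $h=0$ for a short time after $t_0$. On such an interval $\|h\|_s\le1$. Set
\[
c:=\int_0^1g'(u+\lambda h)\,d\lambda,\qquad b_i:=\int_0^1(\pa_{z_i}\mN)(x,j^3(u+\lambda h))\,d\lambda.
\]
After enlarging $M$ once more, we have $\|b_i\|_{L^\infty W^{1,\infty}}\le C\e$ and $b_i\in L^2W^{2,\infty}$. For problem \eqref{closed},
\[
h_t+A_+h+\pa_x(ch)+\sum_{i=0}^3b_i\pa_x^ih=0.
\]
With $z:=qh$ and $\e$ small, integration by parts gives
\[
\tfrac12\tfrac d{dt}\|z\|_0^2+3\|z_x\|_0^2\le2\|z_x\|_0^2+C(1+\|b_3\|_{W^{2,\infty}}^2)\|z\|_0^2.
\]
By Gronwall's lemma, $h=0$.

Now assume \eqref{ham} and omit $B_+$. Then $h$ solves the same equation with $\pa_x^3$ in place of $A_+$. Moreover $b_2=2\pa_xb_3$, and $b_3$ depends only on $x$, $u$, $v$, $u_x$, $v_x$. Hence $b_3\in L^\infty W^{3,\infty}$ and $\pa_tb_3$ is bounded. In the derivative of $\int(1+b_3)^{1/3}h^2\,dx$ the terms containing $h_x^2$ cancel, and the others are bounded by $C\|h\|_0^2$. Again $h=0$.

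\emph{The corollary.} We may assume $\delta>0$. The function $u/\delta$ has to solve \eqref{eq} with the nonlinearity $\delta^{-1}\mN(x,\delta z)$, and with data of norm at most $1$. Since $\mN\in C^{r+1}$, $\mN(x,0)=0$ and $\pa_z\mN(x,0)=0$, this nonlinearity tends to zero in $C^r(\T\times\{|z|\le M\})$ as $\delta\to0$. The scaling preserves \eqref{ham}. Apply Theorem \ref{thm:1} with $g=0$ and $R=1$. \qed

\subsection{Proof of Proposition \ref{prop:obs}}

Take an interval $|x-x_0|\le l$ disjoint from $\om$. Let $\psi:=\exp\{-1/(l^2-(x-x_0)^2)\}$ inside it and $\psi:=0$ elsewhere. Put $y(t):=\int u\psi\,dx$. In case $(ii)$ we have $|y'|\le\|\psi''\|_{L^1}$, which proves the claim.

In case $(i)$, take $p\ge1$ and an even $d\ge\max(4,2p)$, and put $E:=\int\psi'^2u^d\,dx$. Then
\[
y'=\e E+\int\psi'''u\,dx+\int\psi'g(u)\,dx.
\]
On the interval, $(\psi+|\psi'''|)|\psi'|^{-2/d}$ tends to zero at the endpoints and is $O(|x-x_0|^{-2/d})$ at $x_0$. So it belongs to $L^{d/(d-1)}$, and H\"older's inequality gives $|y|+|\int\psi'''u|\le CE^{1/d}$. Since $|\psi'|\le C|\psi'|^{2p/d}$, we also have $|\int\psi'g(u)|\le C(1+E^{p/d})$. Hence $y'\ge c\,y^d-C$, where $c,C>0$ do not depend on $f$. If $y(0)>(C/c)^{1/d}$, then $y$ increases as long as the solution exists, and it never vanishes. \qed

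\subsection{Proof of Theorem \ref{thm:kdv}}

We use two known facts. First, for $s\ge0$ and $f\in L^2H^s$ with zero mean, the Cauchy problem for KdV is globally well-posed in $H^s$, with continuous dependence on the datum \cite{Bou,RZ,LRZ}. Second, for any $s\ge0$, any time and any control region, a sufficiently small datum in $H^s$ with zero mean can be driven to zero by a control in $L^2H^s$ with zero mean \cite{RZ}, \cite[Theorem A]{LRZ}.

By Theorem \ref{thm:1}, any two constants can be joined in any time by a control as regular as we like. By reflection, it is therefore enough to drive $u_0\in H^s$ to its mean $m$, in an arbitrarily short time, by a control with zero mean. Data with mean $m$ that are close to $m$ can be driven to $m$: apply the second fact with the region $(-a,a)$ and a short time $T'$ such that $|m|T'\le a$, and use the Galilean transformation $u=m+\tilde u(t,x-mt)$. So it suffices to get arbitrarily close to $m$ in $H^s$.

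\emph{Reference solutions.} Let $u_0^n$ be smooth functions with mean $m$ that converge to $u_0$ in $H^s$. We solve $v_t+A_+v+vv_x=0$, $v(0)=u_0^n$ on a short interval $[0,\tau]$. For $\mu\ge0$, the Cauchy--Schwarz inequality applied to each Fourier coefficient gives
\[
\|vw\|_{\mu-3/4}\le C(\|v\|_0\|w\|_\mu+\|v\|_\mu\|w\|_0).
\]
Let $N_\mu(v):=\sup_{0<t\le\tau}(\|v\|_\mu+t^{7/8}\|v\|_{\mu+7/4})$. By \eqref{heat},
\[
N_\mu(\mD\pa_x(vw))\le C\tau^{1/8}\big(N_0(v)N_\mu(w)+N_\mu(v)N_0(w)\big).
\]
So, for a small $\tau$ independent of $n$, there are solutions $v^n$ with $N_\mu(v^n)\le C\|u_0^n\|_\mu$ for $0\le\mu\le s+6$. Using the same bound from finitely many later initial times, we see that $v^n(\tau)$ is bounded in $H^{s+6}$. By Theorem \ref{thm:1} we continue $v^n$ on $[\tau,2\tau]$ as a controlled solution that ends at $m$ and is bounded in $X^{s+6}$ there.

Set $\bar u^n:=v^n+(m-[v^n])\beta$. This function joins $u_0^n$ to $m$ and has constant mean. It solves KdV with a control $f^n\in L^\infty H^{s+3}$, which has zero mean and is supported in $\om$. Moreover
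\begin{equation}\label{L1}
\sup_n\int_0^{2\tau}\|\bar u^n\|_{s+7/4}\,dt<\infty.
\end{equation}

\emph{Stability.} Let $u$ solve KdV with the control $f^n$ and a smooth datum with mean $m$. Then $h:=u-\bar u^n$ has zero mean, and
\[
h_t+h_{xxx}+\pa_x(Vh)=0,\qquad V:=\bar u^n+h/2.
\]
We use a corrected energy, as in \cite{CKSTT}. Let $\phi(k):=k\la k\ra^{2s}$ and
\[
E:=\|h\|_s^2-\frac19\sum\frac{\phi(k_1)+\phi(k_2)+\phi(k_3)}{k_1k_2k_3}\,h_{k_1}h_{k_2}h_{k_3},
\]
where the sum is over nonzero integers with $k_1+k_2+k_3=0$. For $s=0$ the sum vanishes.

Let $s>0$, and let $K$ and $k_*$ be the largest and the smallest of the $|k_j|$. By the mean value theorem, the fraction is $O(K^{2s-2})$. The two multipliers
\[
K^{2s-1}\la k_1\ra^{-s}\la k_2\ra^{-s}\la k_3\ra^{\frac12-s},\qquad \la k_1\ra^{-s}\la k_2\ra^{-s}\la k_3\ra^{s-\frac12}
\]
are $O(\la k_*\ra^{-1/2-s})$, and this sequence is square summable. Hence
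\[
\sum K^{2s-1}|h_{k_1}h_{k_2}w_{k_3}|\le C\|h\|_s^2\|w\|_{s-1/2},\qquad \|Vh\|_{s-1/2}\le C\|V\|_s\|h\|_s.
\]
In particular $E=\|h\|_s^2+O(\|h\|_s^3)$.

We now differentiate $E$, for any $s\ge0$. Since $k_1^3+k_2^3+k_3^3=3k_1k_2k_3$, the terms that are cubic in $h$ and do not contain $\bar u^n$ cancel. The contribution of $\bar u^n$ to $\frac d{dt}\|h\|_s^2$ is $i\sum(\phi(k_1)+\phi(k_3))h_{k_1}\bar u^n_{k_2}h_{k_3}$, where $k_2=0$ is allowed. We have
\[
|\phi(k_1)+\phi(k_3)|\le C\la k_2\ra^{s+1}\la k_1\ra^s\la k_3\ra^s,
\]
so this contribution is at most $C\|\bar u^n\|_{s+7/4}\|h\|_s^2$. The remaining terms come from inserting $\pa_x(Vh)$ in the correction. By the estimates above, they are at most $C\|V\|_s\|h\|_s^3$. Thus
\[
|E'|\le C(1+\|\bar u^n\|_{s+7/4})E
\]
as long as $\|h\|_s$ is small. By \eqref{L1}, $\|h(2\tau)\|_s\le C\|h(0)\|_s$ whenever $\|h(0)\|_s$ is small, uniformly in $n$.

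By continuous dependence, this bound extends to the datum $u_0$. So the control $f^n$ drives $u_0$ to within $C\|u_0-u_0^n\|_s$ of $m$, and this distance tends to zero. \qed

\section{Appendix A. Well-posedness of linear operators}\label{sec:WP}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
The backward problem follows from the forward one by reflection. Assume first that $c=0$, and let $\mu$ be any real number. The function $z:=\la D\ra^\mu(qh)$ solves
\[
z_t+(\pa_x-1)^3z+\mathcal Pz=\la D\ra^\mu(qF),\qquad \mathcal P:=\la D\ra^\mu q\,\Pi_b\pa_x^3\,q^{-1}\la D\ra^{-\mu}.
\]
By (T2) below, $\mathcal P-\Pi_b\pa_x^3$ and $\Pi_b\pa_x^3+(\Pi_b\pa_x^3)^*$ have order two, with norms at most $C\|b\|_{W^{1,\infty}}$. Therefore
\[
\tfrac12\tfrac d{dt}\|z\|_0^2+3\|z_x\|_0^2\le\|z\|_0^2+Cb_*\|z\|_1^2+C\|F\|_{\mu-1}\|z\|_1.
\]
For small $b_*$ this gives the required estimate. It also holds for the Fourier--Galerkin approximations of $z$, which gives existence. The same computation at level $\mu-1$ is legitimate for every solution in the stated class, and gives uniqueness. For smooth data, the result at level $\mu+1$ shows that $h\in CH^\mu$. Continuity in time follows in general by density.

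Finally, let $\mu>1/2$. On an interval of length $\tau$ we have $\|\pa_x(ch)\|_{Y^\mu}\le C\tau^{1/2}\|c\|_{L^\infty H^\mu}\|h\|_{X^\mu}$. So the term $\pa_x(ch)$ can be added by a contraction argument on finitely many short intervals.
\end{proof}

\section{Appendix B. Tame estimates}\label{sec:tame}

We use the following standard facts about products, compositions and Bony's paraproduct $\Pi_b$; see \cite[Chapter 2]{BCD} and \cite[Chapters 5 and 6]{Met}.

\smallskip
\noindent(T1) We have $\pa_x\Pi_b=\Pi_{b_x}+\Pi_b\pa_x$, and $\|\Pi_bh\|_\mu\le C\|b\|_{L^\infty}\|h\|_\mu$ for all $\mu$. For $\mu>0$, $\|bh-\Pi_bh\|_\mu\le C\|b\|_\mu\|h\|_{L^\infty}$. These bounds imply the tame product estimate.

\smallskip
\noindent(T2) Let $b$ be real and Lipschitz. Then $\Pi_b-\Pi_b^*$ and the commutator of $\Pi_b$ with a smooth function have order $-1$. The commutators of $\Pi_b$ with $\la D\ra^\nu$ and $\pa_x^j$ have orders $\nu-1$ and $j-1$. All the corresponding operator norms on Sobolev spaces are at most $C\|b\|_{W^{1,\infty}}$.

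\smallskip
\noindent(T3) If $\mu>0$, $k\ge\lceil\mu\rceil+1$ and $\|U\|_{L^\infty}\le M-1$, then
\[
\|\Phi(x,U)\|_\mu\le C_M\|\Phi\|_{C^k(\T\times\{|z|\le M\})}(1+\|U\|_\mu).
\]
If $\Phi$ does not depend on $x$ and $\Phi(0)=0$, the last factor can be replaced by $\|U\|_\mu$.

\begin{lemma}[Paralinearization]\label{lem:para}
Let $s>9/2$ and $M_1>0$. Choose $M$ so that $|j^3u|\le M-1$ whenever $\|u\|_s\le M_1$, and assume \eqref{small}. If $u\in H^{s+1}$ and $\|u\|_s\le M_1$, then $b:=(\pa_{z_3}\mN)(x,j^3u)$ and $\mR:=\mN(x,j^3u)-\Pi_b\pa_x^3u$ satisfy
\[
\|b\|_{W^{1,\infty}}\le C_1\e,\qquad\|\mR\|_{s-1}\le C_1\e(1+\|u\|_{s+1}),
\]
where $C_1$ depends only on $s$ and $M_1$.
\end{lemma}

\begin{proof}
The first bound follows from $H^s\subset W^{4,\infty}$. Let $\Phi:=\mN+\pa_x\mN+\sum_{i=0}^2z_{i+1}\pa_{z_i}\mN$, which is of class $C^{r-1}$. The chain rule and (T1) give
\[
(1+\pa_x)\mR=(b-\Pi_b)\pa_x^4u-\Pi_{b+b_x}\pa_x^3u+\Phi(x,j^3u).
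\]
By (T1) and (T3), each term on the right has $H^{s-2}$ norm at most $C_1\e(1+\|u\|_{s+1})$. The operator $1+\pa_x$ is an isometry from $H^{s-1}$ onto $H^{s-2}$, which proves the second bound.
\end{proof}

\end{document}
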